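\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathsf T}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
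\DeclareMathOperator{\Span}{span}

\title[Analytic and smooth foliations]{Analytic foliations, smooth
foliations and the homology of Haefliger spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq1$. We prove that the map from Haefliger's classifying space for
real analytic foliations of codimension $n$ to its smooth counterpart has
rational relative homology of uncountable dimension. The same holds for the
inclusion of the discrete group of analytic diffeomorphisms of the $n$-torus
in the smooth one. In particular, neither map is a homology equivalence.
\end{abstract}

\maketitle

\section{Foliations, flat bundles, and the main theorem}
\label{sec:result}

For $r\in\{\infty,\omega\}$, let $\Gamma_n^r$ be the \'etale groupoid of
germs of $C^r$ diffeomorphisms of $\R^n$. Its classifying space
$B\Gamma_n^r$ classifies $C^r$ Haefliger structures of codimension $n$ up to
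concordance \cite{Haefliger}. The differential defines a map
$B\Gamma_n^r\to B\mathrm{GL}_n(\R)$, whose homotopy fibre
$B\overline\Gamma{}_n^r$ classifies structures with framed normal bundle.
Put $T=\R^n/2\pi\Z^n$, and let $G^r=\Diff_+^r(T)$. The classifying space
$BG^r$ is always that of the discrete group; it classifies oriented flat
$T$-bundles. Forgetting analyticity gives the \emph{comparison maps}
\begin{equation}\label{eq:comparison}
 B\Gamma_n^\omega\longrightarrow B\Gamma_n^\infty,
 \qquad BG^\omega\longrightarrow BG^\infty .
\end{equation}

In codimension one the fundamental group separates the two theories.
Haefliger proved that $B\overline\Gamma{}_1^\omega$ is aspherical, with a
nontrivial perfect fundamental group \cite{Haefliger}, while
$B\overline\Gamma{}_n^\infty$ is $(n+1)$-connected by the theorems of Mather
and Thurston \cite{Thurston74}. A perfect group does not show in first
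homology, so this leaves open whether analytic and smooth foliations have the
same cobordism invariants.

The known homological results point towards agreement. The identity
components of $G^\omega$ and $G^\infty$ are both simple
\cite{Herman,Thurston74}, and Tsuboi proved perfectness of analytic
diffeomorphism groups for many other manifolds \cite{Tsuboi}. Thurston's
continuous variation of the Godbillon--Vey number already occurs among
analytic foliations \cite{Thurston72}. Kitano, Mitsumatsu and Morita have
constructed analytic versions of further smooth cycles \cite{KMM26}. In
\cite{KMM23} they compare the two maps' sources and targets for $n=1$, and
show that the two circle groups would have different integral homology if
some power of the rational Euler class vanished on $G^\omega$. To our
knowledge, it was not known for any $n$ whether either map in
\eqref{eq:comparison} is a homology equivalence.

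We show that neither is. Set
\begin{equation}\label{eq:q}
 q=5\quad(n=1),\qquad q=n^3+2n^2-n\quad(n\geq2).
\end{equation}

\begin{theorem}\label{thm:main}
Let $n\geq1$.
\begin{enumerate}
\item For some $j$ with $n<j\leq n+q+1$, the space
$H_j(B\Gamma_n^\infty,B\Gamma_n^\omega;\Q)$ has uncountable dimension.
\item For some $j$ with $1\leq j\leq q+1$, the space
$H_j(BG^\infty,BG^\omega;\Q)$ has uncountable dimension.
\end{enumerate}
In particular, neither map in \eqref{eq:comparison} is a rational homology
equivalence.
\end{theorem}

\begin{corollary}[Framed foliations]\label{cor:framed}
For every $n\geq1$, the map
$B\overline\Gamma{}_n^\omega\to B\overline\Gamma{}_n^\infty$ is not a
rational homology equivalence, and hence not a homotopy equivalence.
\end{corollary}

\begin{proof}
Otherwise, comparison of the Serre spectral sequences over
$B\mathrm{GL}_n(\R)$ would contradict Theorem~\ref{thm:main}(1).
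\end{proof}

\begin{corollary}[Flat circle bundles]\label{cor:circle}
For some $j\leq6$, the homomorphism
\[
 H_j(B\Diff_+^\omega(S^1);\Q)\longrightarrow H_j(B\Diff_+^\infty(S^1);\Q)
\]
has a kernel or a cokernel of uncountable dimension.
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:main}(2) with $n=1$ and the exact sequence of the pair.
\end{proof}

The proof is by contradiction. It does not identify the degree $j$, and it
does not decide between the kernel and the cokernel.

Here is the idea. If the relative homology were countable, smooth simplices
could be retracted onto analytic chains. Baire category would then bound the
radius of analyticity of these chains from below. Thus every small analytic
simplex $\sigma$, however thin its domain of holomorphy, would be
\emph{analytically} homotopic to a chain $\Psi\sigma$ that is holomorphic on
a domain of fixed width. This is the homotopy formula \eqref{eq:homotopy}.

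We show that $\Psi\sigma$ has too few parameters for such a formula to hold.
Take diffeomorphisms with about $N^n$ Fourier modes of amplitude
$e^{-\mu N}$, where $\mu$ is small. To the precision that matters,
$\Psi\sigma$ depends on only $O(\mu^nN^n)$ numbers. An invariant $q$-linear
form on vector fields, constructed in \eqref{eq:phi}, turns $q$ infinitesimal
deformations into the cochain \eqref{eq:Phi}. By Lemma~\ref{lem:detector},
this form cannot vanish on a subspace of such small codimension.

Two obstacles remain. First, the homotopy need not depend differentiably, or
even continuously, on $\sigma$. A Sard inequality with explicit dependence on
the dimension shows that most infinitesimal deformations of $\sigma$
nevertheless extend over it, up to exponentially small errors. Second, the
homotopy formula has boundary terms. We cancel them by writing the edges of
$\sigma$ as long products and applying Ramsey's theorem.

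Several ingredients have classical origins. Counting parameters to rule out a
representation of analytic functions goes back to Vitushkin \cite{Vitushkin},
and Lemma~\ref{lem:sard} is a variant of Yomdin's estimates for near-critical
values \cite{Yomdin}. Pairing deformation cocycles through an invariant form
is Goldman's construction \cite{Goldman}. For Wronskians as invariant
operators, see \cite{FeiginFuks}. The determinant potential in
Lemma~\ref{lem:matching} is familiar from online row sampling \cite{CMP}.

Section~\ref{sec:chains} describes the chain model and the retraction, and
Section~\ref{sec:uniform} produces the uniform homotopy.
Section~\ref{sec:detector} constructs the detector. Sections~\ref{sec:lifts}
and~\ref{sec:matching} remove the two obstacles, and
Section~\ref{sec:main-proof} proves the theorem. Two analytic estimates are
proved in Appendix~\ref{app:auxiliary}.

\section{A chain model for the Haefliger space}
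\label{sec:chains}

All chains have real coefficients. This does not affect the dimensions in
Theorem~\ref{thm:main}. Let $C_*(G^r)$ be the unnormalized bar complex. We
write a $p$-simplex either as $(f_1,\dots,f_p)$, with $f_1$ applied first, or
as a tuple of vertices $(x_0,\dots,x_p)$ modulo left translation, with
$f_i=x_i^{-1}x_{i-1}$.

Fix a countable basis of $T$ consisting of round open balls of radius less
than one. An \emph{object} is one of these balls or $T$ itself, and an
\emph{arrow} is an open embedding between objects. Let $\Omega_c^k(U)$ denote
compactly supported smooth $k$-forms twisted by the orientation sheaf. These
push forward along arrows. Put
\[
 \cC^r_j=\bigoplus_{p+k=j}\ \bigoplus_{U_0\to\cdots\to U_p}\Omega_c^{n-k}(U_0),
\]
where the inner sum is over strings of $C^r$ arrows. The differential is the
sum of $(-1)^pd$ and the bar differential
\begin{equation}\label{eq:bar}
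\begin{split}
 \partial(f_1,\dots,f_p;\alpha)={}&(f_2,\dots,f_p;f_{1*}\alpha)
 +\sum_{i=1}^{p-1}(-1)^i(\dots,f_{i+1}f_i,\dots;\alpha)\\
 &+(-1)^p(f_1,\dots,f_{p-1};\alpha).
\end{split}
\end{equation}

\begin{lemma}[Embedding model]\label{lem:model}
There are isomorphisms $H_*(\cC^r)\cong H_*(B\Gamma_n^r;\R)$, compatible with
the comparison map.
\end{lemma}

\begin{proof}
Given a basis of contractible open sets for the objects of an \'etale
groupoid, its classifying space is naturally weakly equivalent to that of the
discrete category of embeddings between these sets that come from the
groupoid \cite{Segal,Moerdijk91,Moerdijk98}. Apply this to the groupoid of
germs on $T$, which is Morita equivalent to $\Gamma_n^r$. By the Poincar\'e
lemma, the subcomplex of $\cC^r$ formed by strings of balls computes
$H_*(B\Gamma_n^r;\R)$.

It remains to show that the quotient is acyclic. There is no arrow from $T$
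to a ball. Filter the quotient by the number of copies of $T$ at the end of a
string. Each graded piece is assembled from copies of the complexes
\[
 \cdots\longrightarrow\bigoplus_{U_0\to U_1\to T}\Omega_c^k(U_0)
 \longrightarrow\bigoplus_{U_0\to T}\Omega_c^k(U_0)
 \longrightarrow\Omega_c^k(T)\longrightarrow0,
\]
where the $U_i$ are balls. These are complexes of $C^\infty(T)$-modules. By a
partition of unity, a cycle is a sum of cycles, each supported in a ball $V$
contained in the images of all the $U_0$ that occur in it. Inserting $V$ at
the front of every string fills such a cycle.
\end{proof}

Let $\cD^r_p$ be the part of $\cC^r_{p+n}$ with $k=n$, so that $\alpha$ is a
function. With the differential \eqref{eq:bar}, this is a complex, and the
projection $\pr:\cC^r_{*+n}\to\cD^r_*$ is a chain map. So is
\[
 \Theta(f_1,\dots,f_p)=(f_1,\dots,f_p;1),
\]
regarded as a map from $C_*(G^r)$ to either $\cC^r_{*+n}$ or $\cD_*^r$.

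We need to measure analytic chains. For a term
$(f_1,\dots,f_p;\alpha)$ of $\cD^\omega$, put
$K_i=f_i\cdots f_1(\supp\alpha)\subset U_i$. The term has \emph{size at most
$t$} if $|\alpha|\leq t$ and every composite $f=f_j\cdots f_{i+1}$ satisfies
\begin{equation}\label{eq:size}
 |\partial^\kappa f|\leq t^{|\kappa|}\kappa!\quad(\kappa\neq0),
 \qquad |(Df)^{-1}|\leq t
\end{equation}
on the $1/t$-neighbourhood of $K_i$. This neighbourhood must lie in $U_i$,
and it is replaced by all of $T$ when $U_i=T$. A chain has size at most $t$
if it is a sum of at most $t$ such terms. Every chain in $\cD^\omega$ has
finite size.

\begin{lemma}[Measurable retraction]\label{lem:retraction}
Suppose that one of the two assertions of Theorem~\ref{thm:main} fails. Then
there are chains $\zeta_1,\zeta_2,\ldots$ in $\cD^\omega$ and linear maps
$R:C_p(G^\infty)\to\cD^\omega_p$, for $p\leq q+1$, such that $R=\Theta$ on
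analytic simplices and
\[
 \partial R\sigma-R\partial\sigma\in\Span(\zeta_1,\zeta_2,\ldots).
\]
Define the \emph{weight} of a simplex $\sigma$ to be the least integer $t$
such that $R\sigma$ has size at most $t$ and
$\partial R\sigma-R\partial\sigma\in\Span(\zeta_1,\dots,\zeta_t)$. The
composite of the weight with any continuous map from a Polish space to
$(G^\infty)^p$ has the Baire property.
\end{lemma}

\begin{proof}
Suppose that (1) fails. Choose countably many relative cycles $z_i$ of
$(\cC^\infty,\cC^\omega)$ whose classes form bases of the relative homology
in degrees $n+1,\dots,n+q+1$. For simplices of dimension $p\leq q+1$, we
construct $A\sigma\in\cC^\omega$, $Z\sigma\in\Span(z_i)$ and
$h\sigma\in\cC^\infty$ with
\begin{equation}\label{eq:induction}
 \Theta\sigma-h\partial\sigma=A\sigma+Z\sigma+\partial h\sigma .
\end{equation}
On analytic simplices, including the $0$-simplex, take $A=\Theta$ and
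$Z=h=0$. In general, by induction, the left side has boundary
$A\partial\sigma+Z\partial\sigma$. Thus $Z\partial\sigma$ is a relative
boundary, and therefore zero. The left side is then a relative cycle, so
\eqref{eq:induction} can be solved. Its boundary reads
$A\partial\sigma=\partial A\sigma+\partial Z\sigma$. Put $R=\pr A$ and
$\zeta_i=\pr\partial z_i$. If there are only finitely many $z_i$, the
remaining $\zeta_i$ are zero.

Smooth arrows, compactly supported forms and finite sums of terms form
standard Borel spaces. The subspace $\cC^\omega$ and the operations in
\eqref{eq:induction} are Borel, and the chains of size at most $t$ form a
$\boldsymbol\Sigma^1_1$ set. The Jankov--von Neumann theorem
\cite[Theorem~18.1]{Kechris} lets us make every choice measurable for the
smallest $\sigma$-algebra containing the Borel sets and closed under the
Suslin operation. Such functions are closed under composition and have the
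Baire property \cite[\S29]{Kechris}. This proves the last assertion.

If (2) fails, use the same argument with $C_*(G^r)$ in place of
$\cC^r_{*+n}$, the identity in place of $\Theta$, and $\Theta$ in place of
$\pr$.
\end{proof}

For the rest of the paper we assume that such a map $R$ exists, and we derive
a contradiction.

\section{A homotopy with uniform bounds}
\label{sec:uniform}

Baire category bounds the weight only on generic simplices in some open set.
We pass to all small analytic simplices by subdividing with generic
barycentres.

For $\varrho>0$, let $\cB_\varrho$ be the separable Banach space of maps
$\id+u$, where $u$ is real and periodic and
\[
 \|u\|_\varrho=\max_i\sum_{k\in\Z^n}|\hat u_i(k)|e^{\varrho|k|_1}<\infty .
\]
For scalar functions this is an algebra norm, so
$\|u\circ(\id+v)\|_{\varrho'}\leq\|u\|_{\varrho'+\|v\|_{\varrho'}}$. This
inequality and the contraction principle give two facts near the identity,
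for $\varrho'<\varrho$. Composition
$\cB_\varrho\times\cB_{\varrho'}\to\cB_{\varrho'}$ and inversion
$\cB_\varrho\to\cB_{\varrho'}$ are continuous. Consequently, left composition
with an element of $\cB_\varrho$ is an open embedding of a small ball of
$\cB_{\varrho'}$ into $\cB_{\varrho'}$.

\begin{proposition}[Uniform homotopy]\label{prop:uniform}
There is $t_0$ with the following property. For every $\varrho>0$ there are
$t\geq t_0$ and a neighbourhood of the identity in $\cB_\varrho$ as follows.
Call a simplex \emph{small} if all $x_i^{-1}x_j$ lie in this neighbourhood.
To each small simplex $\tau$ of dimension $p\leq q$ one can assign a chain
$H\tau\in\cD^\omega_{p+1}$ of size at most $t$, and to each small $q$-simplex
$\sigma$ a chain $\Psi\sigma\in\cD_q^\omega$ of size at most $t_0$, so that
\begin{equation}\label{eq:homotopy}
 \Theta\sigma-\Psi\sigma\equiv\partial H\sigma+H\partial\sigma
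 \pmod{\Span(\zeta_1,\dots,\zeta_t)}.
\end{equation}
The chains $\Theta\tau$ also have size at most $t$.
\end{proposition}

The essential point is that $t_0$ does not depend on $\varrho$.

\begin{proof}
By Lemma~\ref{lem:retraction}, there are $t_1$ and a nonempty open set
$O\subset(G^\infty)^q$ such that the weight is at most $t_1$ on a comeagre
subset of $O$. Put $t_0=(q+1)!\,t_1$.

Given $\varrho$, put $\varrho_j=2^{-j}\varrho$. For $e=(e_1,\dots,e_q)$ near
the identity in $\prod_j\cB_{\varrho_j}$, let $\beta_0=\id$ and
$\beta_j=e_1\cdots e_j$. For $\gamma\in(G^\infty)^q$, with $\gamma_0=\id$,
consider the simplex with vertices
\begin{equation}\label{eq:top}
 (\beta_0\gamma_0,\dots,\beta_q\gamma_q).
\end{equation}
It depends continuously on $(e,\gamma)$, and for fixed $e$ it is a
homeomorphism of $\gamma$ onto the space of $q$-simplices. By the
Kuratowski--Ulam theorem, we can fix $\gamma$ so that \eqref{eq:top} has
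weight at most $t_1$ for comeagrely many $e$ in a neighbourhood of the
identity. A second application of Baire's theorem gives an open box
$O_1\times\cdots\times O_q$ in this neighbourhood, and a comeagre subset
$\cG$ of the box, on which the weights of all the simplices
\begin{equation}\label{eq:prism}
 (\beta_0,\dots,\beta_i,\beta_i\gamma_i,\dots,\beta_k\gamma_k),
 \qquad 0\leq i\leq k\leq q,
\end{equation}
are bounded as well. We include the bound on \eqref{eq:top} in the definition
of $\cG$.

Shrink $O_{q-1},\dots,O_1$ in this order, and then choose the neighbourhood
defining small simplices, so that the following holds for every $k$. If
$x',x''$ are vertices of a small simplex and $e_j',e_j''\in O_j$, then
\begin{equation}\label{eq:close}
 (x''e_1''\cdots e_{k-1}'')^{-1}(x'e_1'\cdots e_{k-1}')
\end{equation}
is so close to the identity in $\cB_{3\varrho_k/2}$ that it carries a fixed
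nonempty open set $O_k'\subset O_k$ into $O_k$. Let $\cG_k$ consist of those
$(e_1,\dots,e_k)$ for which the section of $\cG$ over each initial segment is
comeagre; in particular $\cG_q\subset\cG$. By Kuratowski--Ulam, each element
of $\cG_{k-1}$ extends to $\cG_k$ for comeagrely many $e_k\in O_k$.

We now choose a barycentre $b_\tau\in G^\omega$ for each small simplex $\tau$
of dimension $k\leq q$, equivariantly under left translation. A vertex is its
own barycentre. We require that
\[
 (b_{\tau_0}^{-1}b_{\tau_1},\dots,b_{\tau_{k-1}}^{-1}b_{\tau_k})\in\cG_k
\]
for each complete flag $\tau_0\subset\cdots\subset\tau_k=\tau$. Suppose this
is done for the faces of $\tau$. Fix a facet $\tau'$ and try
$b_\tau=b_{\tau'}e$, with $e\in O_k'$. For any facet $\tau''$, the element
$b_{\tau''}^{-1}b_{\tau'}$ has the form \eqref{eq:close}. Hence
$e\mapsto b_{\tau''}^{-1}b_\tau$ is an open embedding of $O_k'$ in $O_k$.
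Each of the finitely many flags therefore imposes a comeagre condition on
$e$, and $b_\tau$ exists.

Let $\Sd$ be barycentric subdivision with these barycentres. Let $\Sd^\gamma$
be obtained by replacing each $b_\tau$ by $b_\tau\gamma_{\dim\tau}$. Coning
from $b_\tau$ gives a chain homotopy from the identity to $\Sd$. It uses
boundedly many analytic simplices, whose edges stay in a fixed small ball of
$\cB_{\varrho_{q+1}}$. The standard prism gives a chain homotopy from $\Sd$
to $\Sd^\gamma$, and it uses simplices of the form \eqref{eq:prism}. Let $P$
be the sum of the two homotopies, so that
$\id-\Sd^\gamma=\partial P+P\partial$. Put $\Psi=R\Sd^\gamma$ and $H=RP$.
The chain $\Sd^\gamma\sigma$ consists of $(q+1)!$ simplices of the form
\eqref{eq:top}. The size bounds and \eqref{eq:homotopy} follow.
\end{proof}

\section{The Wronskian detector}
\label{sec:detector}

Take $k=3$ if $n=1$, and $k=2$ if $n\geq2$. The bundle of $k$-jets of vector
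fields on an $n$-manifold has rank $u=n\binom{n+k}{n}$. Its graded pieces are
the tensor products of the $j$th symmetric powers of the cotangent bundle
with the tangent bundle, for $0\leq j\leq k$. Its determinant is therefore
naturally the $w$th power of the bundle of $n$-forms, where
\[
 w=\sum_{j=0}^k(j-1)\binom{n+j-1}{j}\geq2 .
\]
Let $W(X_1,\dots,X_u)$ be the exterior product of the $k$-jets of $u$ vector
fields. Contracting with $w-1$ multivectors gives an $n$-form
\begin{equation}\label{eq:phi}
 \phi(X_1,\dots,X_q)=W(X_1,\dots,X_u)
 \prod_{j=0}^{w-2}\det(X_{u+jn+1},\dots,X_{u+jn+n}).
\end{equation}
Here $q=u+n(w-1)$ is the number in \eqref{eq:q}. For example, on the circle,
$\phi$ is the usual Wronskian of $X_1,\dots,X_4$, multiplied by $X_5\,dx$.

The operator $\phi$ is multilinear and natural under local diffeomorphisms.
It has order at most three in each argument. In flat coordinates it has
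constant coefficients, and it is homogeneous of some total order $\ell$.
Since $X_q$ is not differentiated, $\int_{\R^n}\phi$ does not vanish
identically on compactly supported fields.

Suppose that each of $\xi_1,\dots,\xi_q$ assigns a vector field to every
arrow, defined on its domain. Write
$\eta_i^j=(f_{j-1}\cdots f_1)^*\xi_i(f_j)$, and define a linear functional on
$\cD_q^\omega$ by
\begin{equation}\label{eq:Phi}
 \Phi_{\xi_1,\dots,\xi_q}(f_1,\dots,f_q;\alpha)
 =\int\alpha\,\phi(\eta_1^1,\dots,\eta_q^q).
\end{equation}
Put $\delta\xi(f,f')=\xi(f'f)-\xi(f)-f^*\xi(f')$. By naturality of $\phi$,
the terms of \eqref{eq:bar} cancel in pairs, apart from these defects. Thus
the value of \eqref{eq:Phi} on $\partial(f_1,\dots,f_{q+1};\alpha)$ is
\begin{equation}\label{eq:coboundary}
 \sum_{i=1}^q(-1)^i\int\alpha\,\phi\bigl(\eta_1^1,\dots,\eta_{i-1}^{i-1},
 (f_{i-1}\cdots f_1)^*\delta\xi_i(f_i,f_{i+1}),
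 \eta_{i+1}^{i+2},\dots,\eta_q^{q+1}\bigr).
\end{equation}

Let $\cV_N$ be the space of real trigonometric vector fields on $T$ with
frequencies $|k|_\infty\leq N$. We give it the $L^2$ norm $|\cdot|$, and
identify it with $\R^m$, $m=n(2N+1)^n$, by the real Fourier basis.

\begin{lemma}[Detector]\label{lem:detector}
There is $\theta>0$ with the following property. For large $N$, every
subspace $Y\subset\cV_N$ of codimension at most $\theta N^n$ contains
$v_1,\dots,v_q$ with $|v_i|\leq1$ and
$\bigl|\int_T\phi(v_1,\dots,v_q)\bigr|\geq1$.
\end{lemma}

\begin{proof}
Put $\ell'=\ell+n(q-2)/2>0$. Estimating two arguments in $L^2$ and the others
in $L^\infty$ gives
\begin{equation}\label{eq:bernstein}
 \Bigl|\int_T\phi(v_1,\dots,v_q)\Bigr|\leq CN^{\ell'}\prod_i|v_i|
 \qquad(v_i\in\cV_N).
\end{equation}
By density and scaling, there are real Schwartz fields $\psi_i$ on $\R^n$,
with Fourier transforms supported in $[-1,1]^n$, such that
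$c=\int\phi(\psi_1,\dots,\psi_q)\neq0$. For $x\in T$, let
$u_{i,x}\in\cV_N$ be the periodization of
$N^{n/2}\psi_i(N(\,\cdot-x))$. Then $|u_{i,x}|\leq C$, and
\[
 \int_T\phi(u_{1,x},\dots,u_{q,x})=(c+o(1))N^{\ell'}.
\]
The Fourier coefficients of $u_{i,0}$ are $O(N^{-n/2})$. For a unit vector
$v$, the mean over $x$ of $\langle u_{i,x},v\rangle^2$ is therefore
$O(N^{-n})$. Summing over an orthonormal basis of $Y^\perp$, we find an $x$
for which every $u_{i,x}$ is within $C\sqrt\theta$ of $Y$. If $\theta$ is
small, \eqref{eq:bernstein} shows that projecting to $Y$ changes the integral
by at most $|c|N^{\ell'}/2$. Normalize the projections.
\end{proof}

\section{Lifting infinitesimal deformations}
\label{sec:lifts}

Fix $0<\mu\leq1$, and let $t$ be given by Proposition~\ref{prop:uniform} for
$\varrho=\mu/4n$. Fix also an integer $L$, and let $N$ tend to infinity.
Constants denoted by $C$ may depend on all the fixed data, but not on $N$.
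Put
\[
 \lambda=e^{-\mu N},\qquad \epsilon=\lambda^{q+1}.
\]
Given $y_1,\dots,y_L\in[-1,1]^m\subset\cV_N$, define the \emph{letters}
\[
 g_s=\id+\lambda y_s\qquad(1\leq s\leq L).
\]
For $0\leq c_0<\cdots<c_p\leq L$ and $p\leq q$, the \emph{face}
$\tau=[c_0,\dots,c_p]$ is the simplex with edges
$f_i=g_{c_i}\cdots g_{c_{i-1}+1}$. It \emph{involves} the letter $s$ if
$c_0<s\leq c_p$. The letters tend uniformly to the identity in
$\cB_{2\varrho}$, so all faces are small for large $N$.

For each small simplex, fix expressions of $\Theta\tau$, $H\tau$ and, in
dimension $q$, of $\Psi\tau$, as sums of terms of the stated sizes. Let
$\cA_\tau$ be the set of all composites $f_j\cdots f_{i+1}$ in these terms.
Let $\cA$ be the union of the $\cA_\tau$ over all faces. An arrow that occurs
several times is counted once. If $\tau$ does not involve $s$, then
$\cA_\tau$ does not depend on $y_s$.

We replace the arrows by finitely many parameters, using the following lemma.
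Its proof is in Appendix~\ref{app:auxiliary}.

\begin{lemma}[Trigonometric approximation]\label{lem:approx}
For each $t$ there is $c(t)$ as follows. Let $f$ be an analytic arrow
satisfying \eqref{eq:size} on the $1/2t$-neighbourhood of a compact set $K$,
or on all of $T$ if its domain is $T$. For $D\geq1$ there is a self-map
$P(x)=Ax+p(x)$ of $T$ that is within $c(t)e^{-D}$ of $f$ in the $C^{n+5}$
norm on the $1/4t$-neighbourhood of $K$. Here $A$ is an integer matrix, $p$
is a trigonometric polynomial of degree at most $c(t)D$, and all entries and
coefficients are at most $c(t)$.
\end{lemma}

Subdivide $T$ into cubes whose side is sufficiently small in terms of $t$.
Write $K^\square$ for the union of the cubes meeting $K$. For $f\in\cA$, let
$K_f$ be the union of the sets $K_i$ attached to its occurrences. Apply
Lemma~\ref{lem:approx} to $f$ and $K_f^\square$, with $D=2\log(1/\epsilon)$,
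to obtain $P_f=A_fx+p_f$. We make this choice depend only on $f$ and
$K_f^\square$, except that a letter is taken as its own approximation. All
the $p_f$ lie in one space of trigonometric polynomials, of degree $O(N)$,
with a constant independent of $L$.

For each $q$-dimensional face $\sigma$ and each term
$(f_1,\dots,f_q;\alpha)$ of $\Psi\sigma$, choose a second approximation
$P'=A'x+p'$ of $f_1$ near $K_0^\square$, now using $t_0$. Its degree is at
most
\begin{equation}\label{eq:low-degree}
 2c(t_0)(q+1)\mu N .
\end{equation}

A \emph{variation} $\dot p$ consists of trigonometric polynomials $\dot p_f$
and $\dot p'$, of the same degrees as the $p_f$ and $p'$. Its norm is the
Euclidean norm of all their coefficients. It determines vector fields
$\xi(f)=(Df)^{-1}\dot p_f$ for $f\in\cA$, and we put $\xi(f)=0$ for
$f\notin\cA$. Call $\dot p$ \emph{$B$-controlled} if its norm is at most $B$
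and
\begin{equation}\label{eq:controlled}
 \|\delta\xi(f_i,f_{i+1})\|_{C^3(K_{i-1})}\leq N^C\epsilon B,
 \qquad
 \|\dot p_{f_1}-\dot p'\|_{C^3(K_0)}\leq N^C\epsilon B .
\end{equation}
The first inequality is required for all the chosen terms and all $i$, and
the second for all terms of the chains $\Psi\sigma$.

The next estimate replaces differentiability of $H$ and $\Psi$. It is also
proved in Appendix~\ref{app:auxiliary}.

\begin{lemma}[Sard inequality]\label{lem:sard}
Let $F:\R^M\to\R^{M'}$ be a polynomial map, and let $\pi:\R^M\to\R^m$ be the
projection to the first $m$ coordinates. Suppose that $\Delta\geq2$ bounds
$M$, $M'$ and $\deg F$. Put
\[
 S_w=1+dF_w^{\tr}dF_w,\qquad \nu(w)=\det(\pi S_w^{-1}\pi^{\tr})^{1/2}.
\]
There is an absolute constant $C_0$ such that, for every $\nu_0>0$,
\[
 \vol\pi\{w:|w|\leq\Delta,\ |F(w)|\leq\Delta,\ \nu(w)\leq\nu_0\}
 \leq\Delta^{C_0M}\nu_0 .
\]
\end{lemma}

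\begin{proposition}[Lifting lemma]\label{prop:lifting}
Fix $\delta>0$. For large $N$, there are letters $g_1,\dots,g_L$, subspaces
$Y_s\subset\cV_N$ of codimension at most $N^{n-1/2}/\delta$, and linear maps
$\Lambda_s$ from $Y_s$ to the space of variations, with these properties.
For $v\in Y_s$:
\begin{enumerate}
\item $\Lambda_sv$ is $e^{\delta N}|v|$-controlled;
\item its component at $g_s$ is within $2\epsilon e^{\delta N}|v|$ of
$\lambda v$;
\item it vanishes on $\cA_\tau$ whenever $\tau$ does not involve $s$, and on
all arrows occurring in $\zeta_1,\dots,\zeta_t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $s$ and all the $y_{s'}$ with $s'\neq s$. Call the arrows listed in (3)
\emph{frozen}. They form a finite list independent of $y_s$. Let $w$ consist
of $y_s$ and the coefficients of the $p'$ and of the unfrozen $p_f$. There
are $M\leq CN^n$ unknowns. The frozen $p_f$ are treated as constants.
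Consider the expressions
\begin{equation}\label{eq:system}
 \sin\bigl(P_{f_{i+1}f_i}-P_{f_{i+1}}\circ P_{f_i}\bigr),\qquad
 \sin(P_{f_1}-P'),\qquad p_{g_s}-\lambda y_s,
\end{equation}
with one of the first two kinds for each inequality in
\eqref{eq:controlled}. The sine is taken componentwise. Measure them in
$H^{n+4}(K_{i-1}^\square)$, $H^{n+4}(K_0^\square)$ and $L^2(T)$,
respectively. At the actual value of $w$, they have norm at most
$N^C\epsilon^2$.

The system \eqref{eq:system} is determined by the pattern of coincidences
among the arrows, the matrices $A_f$ and $A'$, and the sets of cubes.
Therefore, as $y_s$ varies, only a bounded number of systems occur. The bound
is independent of $N$.

The first two expressions are holomorphic and bounded on a product of complex
$N^{-C}$-neighbourhoods of $T$ and of the intervals in which the coefficients
lie. Expand them in Chebyshev polynomials in $w$ and in Fourier series on
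$T$. Truncation at a suitable degree $N^C$ changes them, and their first
derivatives in $w$, by at most $e^{-N^2}$ in the stated norms. Make this
truncation, choose orthonormal coordinates in the target, and divide the
whole system by $\epsilon$. We obtain a polynomial map $F$ to which
Lemma~\ref{lem:sard} applies, with $\Delta=N^C$ and $\pi(w)=y_s$. At the
actual value of $w$, we have $|F(w)|\leq1$.

Divide $[-1,1]^m$ into equal cubes of side at most $\epsilon$, and restrict
each $y_s$ to their centres. Put $\nu_0=\exp(-N^{n+1/2})$. Call a centre
\emph{bad} if the corresponding actual $w$ has $\nu(w)\leq\nu_0$. The
variable $y_s$ enters $F$ only through the last expression in
\eqref{eq:system}, which is affine. Moving $y_s$ within its cube, with the
other coordinates fixed, therefore preserves $\nu$ and keeps
$|F|\leq\Delta$. By Lemma~\ref{lem:sard}, the proportion of bad centres is at
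most
\[
 C\exp\bigl(CN^n\log N-N^{n+1/2}\bigr),
\]
which tends to zero. This holds for each $s$ and for all values of the other
letters. Hence there is a choice of $(y_1,\dots,y_L)$ that is bad for no $s$.

Fix that choice, and put $S=S_w$ for the system belonging to $s$. The
eigenvalues of $\pi S^{-1}\pi^{\tr}$ lie in $(0,1]$ and have product at least
$\nu_0^2$. At most $N^{n-1/2}/\delta$ of them are smaller than
$e^{-2\delta N}$. Let $Y_s$ be the span of the eigenvectors for the others.
For $v\in Y_s$, the vector
$\dot w=S^{-1}\pi^{\tr}(\pi S^{-1}\pi^{\tr})^{-1}v$ satisfies
\[
 \pi\dot w=v,\qquad
 |\dot w|^2+|dF_w\dot w|^2
 =\langle v,(\pi S^{-1}\pi^{\tr})^{-1}v\rangle\leq e^{2\delta N}|v|^2 .
\]
Let $\Lambda_sv$ be the variation given by $\dot w$, extended by zero on the
frozen arrows. Then (3) holds. Moreover, the linearizations of
\eqref{eq:system} are at most $2\epsilon e^{\delta N}|v|$ on $\dot w$. The
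third of them gives (2). In the first two, we may replace the approximations
by the actual arrows, at a cost of $N^C\epsilon^2|\dot w|$. The first then
becomes
\[
 \dot p_{f_{i+1}f_i}-(Df_{i+1}\circ f_i)\,\dot p_{f_i}
 -\dot p_{f_{i+1}}\circ f_i
 =D(f_{i+1}f_i)\,\delta\xi(f_i,f_{i+1}),
\]
and the second becomes $\dot p_{f_1}-\dot p'$. Sobolev's inequality on each
cube gives \eqref{eq:controlled}.
\end{proof}

\section{Matching the faces}
\label{sec:matching}

For a variation $\dot p$ and a face $\tau$, write $\dot p|_\tau$ for the
components $\dot p_f$ with $f\in\cA_\tau$. They lie in a space of dimension
at most $C_1N^n$, where $C_1$ does not depend on $L$. Thus a face can
distinguish the effects of only boundedly many letters. We use this to make
deformations of consecutive edges agree on the face in which these edges are
composed.

\begin{lemma}[Matching]\label{lem:matching}
Fix $0<\delta\leq1$. If $L$ is large enough, then for large $N$ and the
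letters of Proposition~\ref{prop:lifting}, there are a face
$\sigma=[c_0,\dots,c_q]$, a subspace $Y\subset\cV_N$ of codimension at most
$q\delta N^n$, and linear maps $E_1,\dots,E_q$ from $Y$ to the space of
variations, such that for $v\in Y$ with $|v|\leq1$:
\begin{enumerate}
\item $E_iv$ is a sum of lifts $\Lambda_sv_s$ with $c_{i-1}<s\leq c_i$, and it
is $Ce^{q\delta N}$-controlled;
\item $E_1v=\Lambda_sv$ for a fixed letter $s$;
\item $(E_iv-E_{i+1}v)|_{d_i\sigma}$ has norm at most
$\epsilon e^{q\delta N}$, for $1\leq i<q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $I$ of letters, put $Y_I=\bigoplus_{s\in I}Y_s$. Define
$\Lambda_{\tau,I}(v_s)=\sum_{s\in I}(\Lambda_sv_s)|_\tau$, and put
\[
 J_\tau(I)=\log\det\bigl(1+\epsilon^{-2}\Lambda_{\tau,I}\Lambda_{\tau,I}^{\tr}\bigr).
\]
This is increasing in $I$. For large $N$, it lies between $0$ and
$C_2N^{n+1}$, where $C_2$ is independent of $L$. Put
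$K=\lfloor C_2/\delta^2\rfloor$.

For $1\leq i<q$ and $1\leq k\leq2^{qK+1}$, colour the subsets of
$\{1,\dots,L\}$ with $q+k$ elements as follows. The first $i$ and the last
$q-i$ elements define a face $\tau$, and the middle $k$ elements form a set
$I$. The colour is $\lfloor J_\tau(I)/\delta^2N^{n+1}\rfloor$. The number of
colours does not depend on $L$ or $N$. By Ramsey's theorem, for large $L$
there is a set of any prescribed size on which all these colourings are
constant. Denote their values by $\kappa_i(k)$. They are nondecreasing in $k$
and at most $K$. Hence some power of two, $k\leq2^{qK}$, satisfies
$\kappa_i(2k)=\kappa_i(k)$ for all $i$.

Inside the homogeneous set, choose
\[
 c_0<I_1<c_1<I_2<\cdots<I_q<c_q,\qquad |I_i|=k .
\]
Fix $1\leq i<q$, and put $\tau=d_i\sigma$, $X=\Lambda_{\tau,I_i}$,
$X'=\Lambda_{\tau,I_{i+1}}$ and $S=\epsilon^2+X'X'^{\tr}$. The face $\tau$
omits $c_i$, so homogeneity gives
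\[
 \log\det(1+X^{\tr}S^{-1}X)=J_\tau(I_i\cup I_{i+1})-J_\tau(I_{i+1})
 \leq\delta^2N^{n+1}.
\]
At most $\delta N^n$ eigenvalues of $X^{\tr}S^{-1}X$ exceed $e^{\delta N}$.
For $v$ in the span of the remaining eigenvectors, put $z=S^{-1}Xv$ and
$Q_iv=X'^{\tr}z\in Y_{I_{i+1}}$. Then
\[
 Xv-X'Q_iv=\epsilon^2z,\qquad
 |Q_iv|^2+\epsilon^2|z|^2=\langle Xv,S^{-1}Xv\rangle\leq e^{\delta N}|v|^2 .
\]
In particular, $|Q_iv|\leq e^{\delta N}|v|$ and
$|Xv-X'Q_iv|\leq\epsilon e^{\delta N}|v|$.

Choose $s\in I_1$. Let $Y\subset Y_s\subset Y_{I_1}$ be the subspace on which
$Q_{q-1}\cdots Q_1$ is defined. Its codimension in $\cV_N$ is at most
$(q-1)\delta N^n+N^{n-1/2}/\delta$. Let $E_iv$ be the sum of the lifts of the
components of $Q_{i-1}\cdots Q_1v$. All three assertions follow.
\end{proof}

\section{The comparison map}
\label{sec:main-proof}

It remains to evaluate the homotopy formula on the matched deformations. The
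order of the choices matters: $t_0$ is fixed before $\mu$, the constant $t$
before $L$, and $N$ last.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that one of the assertions fails. Let $t_0$ and $\theta$ be given by
Proposition~\ref{prop:uniform} and Lemma~\ref{lem:detector}. Choose
$0<\mu\leq1$ so that
\begin{equation}\label{eq:mu}
 qt_0n\bigl(5c(t_0)(q+1)\mu\bigr)^n\leq\theta/2 .
\end{equation}
This determines $\varrho$ and $t$. Choose $\delta>0$ with
$q\delta\leq\theta/2$ and $q^2\delta\leq\mu/2$. Take $L$, and then $N$, large
enough for Lemma~\ref{lem:matching}.

Restrict $Y$ by requiring that each $E_iv$ have $\dot p'=0$ for every term of
$\Psi\sigma$. By \eqref{eq:low-degree} and \eqref{eq:mu}, this imposes at most
$\theta N^n/2$ linear conditions. Lemma~\ref{lem:detector} therefore supplies
$v_1,\dots,v_q$ in the restricted space, with $|v_i|\leq1$ and
\begin{equation}\label{eq:large}
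 \Bigl|\int_T\phi(v_1,\dots,v_q)\Bigr|\geq1 .
\end{equation}
Write $\xi_{i,j}$ for the vector fields determined by $E_iv_j$, and define
\[
 \Phi=\sum_{\varsigma\in\mathfrak S_q}\sgn(\varsigma)\,
 \Phi_{\xi_{\varsigma(1),1},\dots,\xi_{\varsigma(q),q}} .
\]
All the variations used are $Ce^{q\delta N}$-controlled. Call a number
\emph{negligible} if it is at most
\[
 N^C\epsilon e^{q^2\delta N}\leq N^C\lambda^{q+1/2}.
\]

We evaluate $\Phi$ on the terms of \eqref{eq:homotopy}. It vanishes on
$\zeta_1,\dots,\zeta_t$ by Proposition~\ref{prop:lifting}(3). The value
$\Phi(\partial H\sigma)$ is negligible by \eqref{eq:coboundary} and the first
inequality in \eqref{eq:controlled}. The value $\Phi(\Psi\sigma)$ is
negligible by the second inequality, since the $\dot p'$ vanish.

Next consider $H\partial\sigma$. The face $d_0\sigma$ involves none of the
letters used by $E_1$, and $d_q\sigma$ involves none of those used by $E_q$.
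Every summand of $\Phi$ uses both $E_1$ and $E_q$. Hence
\[
 \Phi(Hd_0\sigma)=\Phi(Hd_q\sigma)=0 .
\]
For $1\leq i<q$, pair the summands by interchanging the values $i$ and $i+1$
of the permutation. By Lemma~\ref{lem:matching}(3), the two summands in each
pair cancel on $Hd_i\sigma$ up to a negligible error. It follows from
\eqref{eq:homotopy} that
\begin{equation}\label{eq:small}
 |\Phi(\Theta\sigma)|\leq N^C\lambda^{q+1/2}.
\end{equation}

Finally, we compute $\Phi(\Theta\sigma)$ directly. Let $f_1,\dots,f_q$ be the
edges of $\sigma$. For $i\neq i'$, the edge $f_{i'}$ involves none of the
letters used by $E_i$, so $\xi_{i,j}(f_{i'})=0$. Only the identity
permutation contributes. We claim that, in the $C^3$ norm,
\begin{equation}\label{eq:edges}
 \xi_{i,j}(f_i)=\lambda v_j+O(N^C\lambda^2).
\end{equation}
All edges are within $N^C\lambda$ of the identity in $C^4$, and the defects
in \eqref{eq:controlled} are $O(N^C\lambda^2)$. For $i=1$, split $f_1$ at the
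letter $s$ of Lemma~\ref{lem:matching}(2). The other factors are frozen, so
\eqref{eq:edges} follows from Proposition~\ref{prop:lifting}(2). For the
inductive step, the edge $f_{i+1}f_i$ belongs to $d_i\sigma$. Up to errors
$O(N^C\lambda^2)$, Lemma~\ref{lem:matching}(3) and \eqref{eq:controlled} give
\[
 \xi_{i,j}(f_i)\approx\xi_{i,j}(f_{i+1}f_i)\approx\xi_{i+1,j}(f_{i+1}f_i)
 \approx f_i^*\xi_{i+1,j}(f_{i+1}).
\]
This proves \eqref{eq:edges}. Consequently
\[
 \Phi(\Theta\sigma)=\lambda^q\int_T\phi(v_1,\dots,v_q)+O(N^C\lambda^{q+1}).
\]
Since $\lambda=e^{-\mu N}$, this contradicts \eqref{eq:large} and
\eqref{eq:small} for large $N$.
\end{proof}

\appendix

\section{Auxiliary estimates}
\label{app:auxiliary}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Constants in this proof depend only on $n$ and $t$. If the domain of $f$ is
$T$, write $f(x)=Ax+u(x)$ with $u$ periodic and bounded, and put $\chi=1$.

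If the domain is a ball, put $A=0$ and lift $f$ to $\R^n$. The lift has
bounded oscillation on each component of the $3/8t$-neighbourhood of $K$.
Subtracting a locally constant function with values in $2\pi\Z^n$ gives a
bounded lift $u$ there. For every integer $J\geq1$, there is a cutoff $\chi$
supported in this neighbourhood, equal to one on the $1/4t$-neighbourhood,
and satisfying $|\partial^\kappa\chi|\leq(cJ)^{|\kappa|}$ for
$|\kappa|\leq J$ \cite[Theorem~1.4.2]{Hormander}.

In both cases, the derivatives of $\chi u$ of order $J$ are at most
$(c'J)^J$. Thus
\[
 |\widehat{\chi u}(k)|\leq(c'J/|k|_\infty)^J\qquad(k\neq0).
\]
Take $J=\lceil D\rceil+2n+6$, and let $p$ be the Fourier series of $\chi u$
truncated at $|k|_\infty\leq e^2c'J$. Its coefficients are bounded. The error
in $C^{n+5}$ is at most $c''J^{2n+5}e^{-2J}$, which is $O(e^{-D})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sard}]
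Let $E$ be the projection whose volume is to be estimated. Write $w=(y,z)$,
with $y=\pi w$, and put
\[
 \psi=|w|^2+|F|^2+\nu^2/\nu_0^2 .
\]
Fix $y\in E$ and $b\in[0,1]^{M-m}$. The function
$z\mapsto\psi(y,z)-b\cdot z$ attains a minimum, and this minimum is at most
$3\Delta^2$. Since $b\cdot z\leq(M+\psi)/2$, the minimizer satisfies
$\psi\leq9\Delta^2$, as well as $\partial_z\psi=b$. Thus the image of
\[
 \Omega=\{\psi\leq9\Delta^2,\ \partial_z\psi\in[0,1]^{M-m}\}
\]
under $(\pi,\partial_z\psi)$ contains $E\times[0,1]^{M-m}$, and
\begin{equation}\label{eq:volume}
 \vol E\leq\int_\Omega|\det d(\pi,\partial_z\psi)| .
\end{equation}

Put $\Xi=(w,F)$, so that $S=d\Xi^{\tr}d\Xi$. The matrix
$V=\pi S^{-1}d\Xi^{\tr}$ satisfies $V\,d\Xi=\pi$ and
$VV^{\tr}=\pi S^{-1}\pi^{\tr}$. By the Cauchy--Binet formula,
\[
 dy_1\wedge\cdots\wedge dy_m=\sum_I\det(V_I)\,d\Xi_I,
 \qquad \sum_I\det(V_I)^2=\nu^2,
\]
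where $I$ runs over the at most $(2\Delta)^m$ sets of $m$ components of
$\Xi$. On $\Omega$ we have $\nu\leq3\Delta\nu_0$. Hence \eqref{eq:volume} is
at most
\[
 3\Delta\nu_0\sum_I\int_\Omega|\det d(\Xi_I,\partial_z\psi)| .
\]

By Jacobi's identity, $\nu^2=\det S_{zz}/\det S$, where $S_{zz}$ is the block
of $S$ belonging to $z$. Also $\det S\geq1$. After multiplication by
$(\det S)^2$ where needed, the equations for a fibre of
$(\Xi_I,\partial_z\psi)$ become polynomial, of degree at most $6\Delta^2$.
By B\'ezout's theorem, a regular value has at most $(6\Delta^2)^M$ preimages.
The image of $\Omega$ lies in $[-3\Delta,3\Delta]^m\times[0,1]^{M-m}$. The
area formula now gives
\[
 \vol E\leq3\Delta\nu_0\,(2\Delta)^m(6\Delta)^m(6\Delta^2)^M
 \leq\Delta^{C_0M}\nu_0 . \qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\raggedright

\bibitem{CMP}
M.~B. Cohen, C.~Musco and J.~Pachocki,
\emph{Online row sampling},
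Theory Comput. \textbf{16} (2020), article~15.

\bibitem{FeiginFuks}
B.~L. Feigin and D.~B. Fuks,
\emph{Invariant skew-symmetric differential operators on the line and Verma
modules over the Virasoro algebra},
Funct. Anal. Appl. \textbf{16} (1982), 114--126.

\bibitem{Goldman}
W.~M. Goldman,
\emph{The symplectic nature of fundamental groups of surfaces},
Adv. Math. \textbf{54} (1984), 200--225.

\bibitem{Haefliger}
A.~Haefliger,
\emph{Homotopy and integrability},
in: Manifolds, Amsterdam 1970, Lecture Notes in Mathematics \textbf{197},
Springer, 1971, 133--163.

\bibitem{Herman}
M.~R. Herman,
\emph{Sur le groupe des diff\'eomorphismes $\R$-analytiques du tore},
in: Differential Topology and Geometry, Lecture Notes in Mathematics
\textbf{484}, Springer, 1975, 36--42.

\bibitem{Hormander}
L.~H\"ormander,
\emph{The Analysis of Linear Partial Differential Operators I},
second edition, Springer, 1990.

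\bibitem{Kechris}
A.~S. Kechris,
\emph{Classical Descriptive Set Theory},
Graduate Texts in Mathematics \textbf{156}, Springer, 1995.

\bibitem{KMM23}
T.~Kitano, Y.~Mitsumatsu and S.~Morita,
\emph{Remarks on flat $S^1$-bundles, $C^\infty$ vs $C^\omega$},
arXiv:2308.16414, 2023.

\bibitem{KMM26}
T.~Kitano, Y.~Mitsumatsu and S.~Morita,
\emph{Real analytic lift of foliations of Thurston and Tsuboi},
arXiv:2606.01017, 2026.

\bibitem{Moerdijk91}
I.~Moerdijk,
\emph{Classifying toposes and foliations},
Ann. Inst. Fourier \textbf{41} (1991), 189--209.

\bibitem{Moerdijk98}
I.~Moerdijk,
\emph{Proof of a conjecture of A.~Haefliger},
Topology \textbf{37} (1998), 735--741.

\bibitem{Segal}
G.~Segal,
\emph{Classifying spaces related to foliations},
Topology \textbf{17} (1978), 367--382.

\bibitem{Thurston72}
W.~Thurston,
\emph{Noncobordant foliations of $S^3$},
Bull. Amer. Math. Soc. \textbf{78} (1972), 511--514.

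\bibitem{Thurston74}
W.~Thurston,
\emph{Foliations and groups of diffeomorphisms},
Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.

\bibitem{Tsuboi}
T.~Tsuboi,
\emph{On the group of real analytic diffeomorphisms},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 601--651.

\bibitem{Vitushkin}
A.~G. Vitushkin,
\emph{On Hilbert's thirteenth problem and related questions},
Russian Math. Surveys \textbf{59} (2004), 11--25.

\bibitem{Yomdin}
Y.~Yomdin,
\emph{The geometry of critical and near-critical values of differentiable
mappings},
Math. Ann. \textbf{264} (1983), 495--515.

\end{thebibliography}
\end{document}
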